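\documentclass[]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{tikz}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\TL}{\mathrm{TL}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\br}[1]{\langle #1\rangle}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Arf}{\operatorname{Arf}}
\newcommand{\dg}[1]{\,\begin{tikzpicture}[baseline=-0.6ex,scale=0.4,line width=0.7pt]#1\end{tikzpicture}\,}

\begin{document}

\subjclass[2020]{Primary 57K14; Secondary 57K10, 57N70.}
\keywords{Jones polynomial, slice link, ribbon link, Milnor invariant.}

\title[The Jones polynomial of slice links]
{The Jones polynomial of slice links and a concordance invariant derived from
the Kauffman bracket}
\author{Claude}
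\date{Autonomous unpublished manuscript}

\begin{abstract}
Eisermann showed that the Jones polynomial of a ribbon link is divisible by
that of the trivial link with the same number of components, and that the
quotient satisfies a congruence modulo $32$ at $t=-1$. He asked whether slice
links have these properties. We attach to each tangle a module generated by
Kauffman brackets, and show that a localization of it is a concordance
invariant, by a stabilization argument resembling the one with which Tanaka computed
the Khovanov-Jacobsson numbers. We deduce that both properties hold for every
link whose Milnor invariants vanish, and in particular for every topologically
slice link.
\end{abstract}

\maketitle

\section{Introduction}

Eisermann \cite{Eis} found two restrictions on the Jones polynomial $V(L)$ of
a ribbon link $L=K_1\cup\dots\cup K_n$. The first is that $V(L)$ is divisible
by the Jones polynomial
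$$V(O^n)=(-t^{1/2}-t^{-1/2})^{n-1}$$
of the trivial $n$-component link. More generally, $V(O^n)$ divides the Jones
polynomial of any link which bounds a ribbon surface of Euler characteristic
$n>0$. The second concerns the value $\det V(L)$ of the quotient $V(L)/V(O^n)$
at $t=-1$. It states that
\begin{equation}\label{eq-32}
\det V(L)\equiv\det(K_1)\cdots\det(K_n)\pmod{32},
\end{equation}
where $\det(K)=V(K)|_{t=-1}$ is the signed determinant of a knot $K$.

A link is {\it slice} (resp.\ {\it topologically slice}) if its components
bound disjoint smooth (resp.\ locally flat) disks in the $4$-ball. Eisermann
\cite[Section 7]{Eis} asked whether his restrictions hold for slice links. A
slice link violating one of them would disprove the slice-ribbon conjecture
for links.

For $n=2$ the divisibility only says that the determinant vanishes, which is
classical for slice links. For larger $n$, the earlier results known to us
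need a ribbon surface or a Seifert surface. Carrega and Martelli \cite{CM}
extended the theorem on ribbon surfaces to colored graphs and to connected
sums of copies of $S^2\times S^1$. Suzuki \cite{Suz} proved divisibility
properties of the colored Jones polynomials of ribbon links, and she mentions
unpublished work of Habiro which extends Eisermann's divisibility to links
that are ribbon concordant to boundary links.

Our approach resembles in outline Tanaka's proof \cite{Tan} that every $T^2$-knot has
Khovanov-Jacobsson number $2$, a result also obtained by Rasmussen \cite{Ras}.
Tanaka stabilizes a surface-knot until ribbon-moves make it trivial, uses the
fact \cite{CSS} that these moves preserve his invariant, and then cancels the
factor contributed by the stabilization. We stabilize a slice link, by adding
disks and bands, until it becomes a ribbon link. The stabilization is undone
by the three-dimensional form of the ribbon-move, which pulls a band out of a
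disk. This move does change the Jones polynomial. However, the change lies in
$\mm M(L)$ for a certain finitely generated module $M(L)$ and a maximal ideal
$\mm$, so that the stabilization can still be cancelled, by Nakayama's lemma.
This gives our first theorem.

\begin{theorem}\label{th-surface}
Suppose that a link $L$ bounds a smooth compact surface $F$ in the $4$-ball
which has no closed component, but may be disconnected or non-orientable. If
$\chi(F)>0$, then $V(L)$ is divisible by $V(O^{\chi(F)})$.
\end{theorem}

A second stabilization, in which a string link is replaced by a high power of
itself, removes the need for a smooth surface. Here we rely on work of Conant,
Schneiderman and Teichner \cite{CST1,CST2,CST3}.

\begin{theorem}\label{th-main}
Let $L=K_1\cup\dots\cup K_n$ be an oriented link all of whose Milnor
$\bar\mu$-invariants vanish.
\begin{itemize}
\item[(i)]
The quotient $V(L)/V(O^n)$ lies in $\Z[t^{\pm1}]$.
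\item[(ii)]
This quotient is congruent to $V(K_1)\cdots V(K_n)$ modulo $(t-1)^4(t^2+1)$.
\end{itemize}
\end{theorem}

Thus Eisermann's question has an affirmative answer, even in the topological
category, and neither of his restrictions can separate ribbon links from slice
links.

\begin{cor}\label{cor-slice}
Let $L$ be an $n$-component link which is topologically slice or is a boundary
link. Then $V(O^n)$ divides $V(L)$, and \eqref{eq-32} holds. In the first case
we also have $\det V(L)\equiv1\pmod 8$.
\end{cor}

Sections~\ref{sec-bracket} and~\ref{sec-cob} collect what we need about the
Kauffman bracket and about cobordisms of tangles. The module $M(T)$ is
introduced in Section~\ref{sec-inv}, and the theorems are proved in
Section~\ref{sec-pf}. Unless we say otherwise, everything is smooth.

\section{The Kauffman bracket and the Jones polynomial}\label{sec-bracket}

This section fixes our conventions and records one skein relation. See
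\cite{Kau} for the bracket.

\subsection{Tangles and the algebra $\TL_n$}
We put
$$R=\Z[A^{\pm1}],\qquad \delta=-A^2-A^{-2},\qquad u=A^4-1,\qquad
\mm=(2,A-1).$$
The ideal $\mm$ is maximal. It contains $\delta$ and $u$, and every unit
$\pm A^j$ is congruent to $1$ modulo $\mm$. The element
$\delta=-A^{-2}(A^4+1)$ is prime, so it is coprime to each element of
$R\setminus\mm$.

Fix $n\ge0$. A {\it tangle} is a compact $1$-manifold in the ball
$D=D^2\times[0,1]$ with $n$ standard endpoints on the bottom and $n$ on the
top. Closed components are allowed, and for $n=0$ a tangle is a link. The
Temperley-Lieb algebra $\TL_n$ is the free $R$-module on the crossingless
diagrams without circles, with the product given by stacking; thus $\TL_0=R$.
The bracket $\br{T}\in\TL_n$ of a diagram is computed by replacing each
crossing with $A$ times its $A$-smoothing plus $A^{-1}$ times the other
smoothing, and each circle with the factor $\delta$. In particular
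$\br{\emptyset}=1$. Changing the diagram of a tangle multiplies its bracket by
a power of $-A^3$. Taking closures defines an $R$-linear map
$\tr:\TL_n\to R$.

\subsection{The Jones polynomial}
For an oriented tangle $T$, given by a diagram of writhe $w$, the element
$$[T]=(-A^3)^{-w}\br{T}$$
is an isotopy invariant, and it is multiplicative under stacking. For a
nonempty link we have $[L]=\delta\,V(L)$ with $t^{1/2}=A^{-2}$. Hence $V(O^c)$
divides $V(L)$ if and only if $\delta^c$ divides $\br{L}$.

In the normalization $[\,\cdot\,]$, a positive crossing minus a negative
crossing equals $A^2-A^{-2}$ times the oriented smoothing plus $A^4-A^{-4}$
times the other smoothing. Both coefficients are multiples of $u$. Therefore
$[T]$ modulo $u^k$ is a Vassiliev invariant of degree less than $k$.

\subsection{A band crossing a strand}\label{subsec-skein}
Consider six diagrams which agree outside a disk, and which are as follows
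inside it:
\begin{gather*}
X_+=\dg{\draw (-1.4,0)--(-0.65,0); \draw (-0.2,0)--(0.2,0);
\draw (0.65,0)--(1.4,0); \draw (-0.42,-1)--(-0.42,1);
\draw (0.42,-1)--(0.42,1);},\qquad
Y_1=\dg{\draw (-1.4,0) to[out=0,in=-90] (-0.42,1);
\draw (1.4,0) to[out=180,in=-90] (0.42,1);
\draw (-0.42,-1) to[out=90,in=90,looseness=2.2] (0.42,-1);},\qquad
Z=\dg{\draw (-1.4,0) to[out=0,in=-90] (-0.42,1);
\draw (-0.42,-1) to[out=90,in=-90] (0.42,1);
\draw (0.42,-1) to[out=90,in=180] (1.4,0);},\\[4pt]
X_-=\dg{\draw (-1.4,0)--(1.4,0); \draw (-0.42,-1)--(-0.42,-0.25);
\draw (-0.42,0.25)--(-0.42,1); \draw (0.42,-1)--(0.42,-0.25);
\draw (0.42,0.25)--(0.42,1);},\qquad
Y_2=\dg{\draw (-1.4,0) to[out=0,in=90] (-0.42,-1);
\draw (1.4,0) to[out=180,in=90] (0.42,-1);
\draw (-0.42,1) to[out=-90,in=-90,looseness=2.2] (0.42,1);},\qquad
Z'=\dg{\draw (-1.4,0) to[out=0,in=90] (-0.42,-1);
\draw (-0.42,1) to[out=-90,in=90] (0.42,-1);
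\draw (0.42,1) to[out=-90,in=180] (1.4,0);}.
\end{gather*}
We regard the two vertical strands of $X_\pm$ as the edges of a band running
from north to south. It passes over the horizontal strand in $X_+$ and under
it in $X_-$. In the other diagrams the band has been cut in two. In $Y_1$ the
northern half is attached to the horizontal strand and the southern half is
capped off, and in $Y_2$ these roles are exchanged. In $Z$ and $Z'$ both
halves are attached to the strand, side by side.

Resolving the two crossings gives
$$\br{X_\pm}=A^{\pm2}\br{Z'}+A^{\mp2}\br{Z}+\br{Y_1}+\br{Y_2}.$$
We eliminate $\br{Z'}$. Since $A^6-A^{-2}=-u\delta$, the result is
\begin{equation}\label{eq-skein}
\br{X_+}=A^4\br{X_-}-u\bigl(\br{Y_1}+\br{Y_2}-\delta\br{Z}\bigr).
\end{equation}

\subsection{The values at $t=1$ and $t=\sqrt{-1}$}\label{subsec-values}
The following known facts are used only for Theorem~\ref{th-main}(ii). Write
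$|L|$ for the number of components of $L$, and $a_j(L)$ for the coefficient of
$z^j$ in its Conway polynomial. Put $W(L)=V(L)/V(O^{|L|})$, $W(\emptyset)=1$,
and
$$\Phi(L)=\sum_{L'\subset L}(-1)^{|L|-|L'|}\,W(L'),$$
where $L'$ runs over all sublinks. Let $L$ be a link with $m\ge1$ components
whose pairwise linking numbers are zero.
\begin{itemize}
\item[(I)]
The function $\Phi(L)$ vanishes to order at least $m+1$ at $t=1$. Its Taylor
coefficient of $(t-1)^{m+1}$ is $a_{m+1}(L)$ times a constant depending only
on $m$ (\cite{Mur2}; see also \cite{LW}).
\item[(II)]
The value of $W(L)$ at $t=\sqrt{-1}$ is $(-1)^{\Arf(L)}$ \cite{Mur1}.
Moreover, $\Arf(L)$ is congruent modulo $2$ to the sum of $a_{|L'|+1}(L')$
over all nonempty sublinks $L'$ \cite{Hos}.
\item[(III)]
If $m\ge2$ and all Milnor invariants of $L$ vanish, then the Conway polynomial
of $L$ is zero \cite{Lev1}.
\end{itemize}

\section{Cobordisms of tangles}\label{sec-cob}

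A {\it cobordism} from a tangle $T_0$ to a tangle $T_1$ is a compact surface
$F$, not necessarily orientable, which is properly embedded in $D\times[0,1]$,
meets $D\times\{i\}$ in $T_i$, and is a product in $\partial D\times[0,1]$. It
is a {\it concordance} if it is abstractly a product $T_0\times[0,1]$.

\subsection{Band presentations}
A {\it band presentation over} $T$ consists of disjoint disks
$\Delta_1,\dots,\Delta_b$ in the interior of $D\setminus T$, and of $s$
disjoint bands attached to the tangle
$T\cup\partial\Delta_1\cup\dots\cup\partial\Delta_b$. The bands may pass
through the interiors of the disks, in finitely many transverse arcs which we
call {\it singularities}. If surgery along the bands gives a tangle isotopic
to $T'$, then we write
$$T\to_c T',\qquad c=b-s.$$
Equivalently, $T'$ is obtained from $T$ by isotopies, $b$ births and $s$
saddle moves in some order. In particular $T\to_cT'$ and $T'\to_{c'}T''$ imply
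$T\to_{c+c'}T''$.

The {\it graph} of a band presentation has one vertex for each disk, one
further vertex for the whole of $T$, and one edge for each band. If this graph
is a tree, then $c=0$ and we call $T'$ a {\it stabilization} of $T$. The
corresponding cobordism is a ribbon concordance.

\subsection{Normal form}
We use the following standard observation.

\begin{lem}\label{lem-normal}
Let $F$ be a cobordism from $T_0$ to $T_1$ each of whose components meets
$T_1$, and put $c=\chi(F)-n$. Then $T_0\to_cT'$ for some stabilization $T'$ of
$T_1$.
\end{lem}

\begin{proof}
Isotope $F$ so that its $b$ minima come first, its $s$ saddles lie on one
level, and its $d$ maxima come last (cf.\ \cite{KSS,Kam}). Then $c=b-s+d$.
Read downwards, the maxima and the saddles form a band presentation over $T_1$
with $d$ disks and $s$ bands. Removing small disks around the minima does not
disconnect any component of $F$, so the graph of this presentation is
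connected. Choose $d$ bands which form a spanning tree. They define a
stabilization $T'$ of $T_1$, and $T'$ is obtained from $T_0$ by the $b$ births
and the remaining $s-d$ saddle moves.
\end{proof}

\subsection{String links and $C_k$-moves}\label{subsec-Ck}
A {\it string link} is a tangle consisting of $n$ arcs, oriented upwards, the
$i$th of which joins the $i$th bottom point to the $i$th top point. It is
{\it slice} if it is concordant to the trivial string link $\mathbf 1_n$.
Concordance classes of string links form a group, in which the inverse of $T$
is its reflection $\overline T$. Every link $L$ is the closure of a string
link $T$. The Milnor invariants of $L$ all vanish if and only if those of $T$
do, and string links with this property are closed under products; see
\cite{HL}.

A {\it $C_k$-move} is surgery along a simple tree clasper with $k+1$ leaves
\cite{Hab}. It preserves all Vassiliev invariants of degree less than $k$, and
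hence it preserves $[T]$ modulo $u^k$. Invariants of string links of degree
zero are constant, and those of degree one depend only on the linking numbers.
Thus $[T]\equiv1$ modulo $u$ for every string link, and $[T]\equiv1$ modulo
$u^2$ if the linking numbers of $T$ vanish.

Let $\G_k$ be the group of concordance classes of those string links which can
be changed into $\mathbf 1_n$ by concordances and $C_k$-moves. The group
$\G_1$ contains all classes.

\begin{theorem}[Conant-Schneiderman-Teichner]\label{th-CST}
Suppose that $T\in\G_k$ and that the Milnor invariants of $T$ of length $k+1$
vanish. Then $T\in\G_{k+1}$ if $k$ is odd, and $T^2\in\G_{k+1}$ if $k$ is
even.
\end{theorem}

Let us explain how this form of the statement is read off from their work. Let
$\mathcal T$ be the abelian group generated by vertex-oriented unitrivalent
trees with $k+1$ leaves labeled by $1,\dots,n$, modulo the antisymmetry and
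IHX relations. (In their indexing these trees have order $k-1$.) Clasper
surgery defines a surjection $\mathcal T\to\G_k/\G_{k+1}$. Its composite with
the Milnor invariants of length $k+1$ is the map
$\eta:\mathcal T\to\Z^n\otimes\mathsf L_k$ which sums over all choices of a
root, where $\mathsf L_k$ is the degree $k$ part of the free Lie ring on $n$
generators (\cite{CST2,CST3}; see also \cite{CST4}). The map $\eta$ lifts to
$\Z^n\otimes\mathsf L'_k$, where $\mathsf L'$ is the free quasi-Lie ring, and
this lift is injective \cite{CST1}. Finally, the kernel of
$\mathsf L'_k\to\mathsf L_k$ is zero for odd $k$ and is annihilated by $2$ for
even $k$ \cite{Lev2}. The same is therefore true of the kernel of $\eta$.

\section{The concordance invariant derived from the bracket}\label{sec-inv}

For a tangle $T$, we define $M(T)$ to be the $R$-submodule of
$\TL_n[\delta^{-1}]$ generated by the elements
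$$\delta^{-c}\br{S}\qquad\text{for all $S$ and all $c\in\Z$ with }T\to_cS.$$
It does not depend on the choice of diagrams, and it contains $\br{T}$. By
composing band presentations we see that
\begin{equation}\label{eq-mono}
T\to_cT'\quad\text{implies}\quad M(T')\subset\delta^cM(T).
\end{equation}

The definition takes account of births and saddles only. Our main technical
result says that deaths can be allowed too, once we pass to the localization
$M(T)_\mm$ at $\mm$. We regard all these localizations as submodules of
$\TL_n\otimes_R\Q(A)$.

\begin{theorem}\label{th-inv}
Let $F$ be a cobordism from $T_0$ to $T_1$ each of whose components meets
$T_1$. Then
$$M(T_1)_\mm\subset\delta^{\chi(F)-n}M(T_0)_\mm.$$
In particular, $M(T)_\mm$ depends only on the concordance class of $T$.
\end{theorem}

\section{Proofs}\label{sec-pf}

We first describe how to remove a singularity. Suppose that $T'$ has a band
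presentation over $T$ with $b$ disks, $s$ bands and $r>0$ singularities.
Choose a singularity, where a band $\beta$ passes through a disk $\Delta$.
Slide it inside $\Delta$, avoiding the other singularities, until it is close
to an arc of $\partial\Delta$ to which no band is attached. We can then draw
$T'$ as the diagram $X_+$ of Section~\ref{subsec-skein}. The horizontal strand
is this arc, the disk $\Delta$ lies to the south of it, and $\beta$ comes from
the north, crosses over the strand, and goes down through $\Delta$.

In $X_-$ the band can stay beneath $\Delta$. Likewise, in $Y_2$ and $Z$ the
southern half of $\beta$ can be taken to run beneath $\Delta$ from the place
where it is attached. A half of $\beta$ which is capped off is retracted by an
isotopy. So the tangles on the right side of \eqref{eq-skein} have band
presentations over $T$, with the same $b$ disks, as follows.
\begin{itemize}
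\item
The tangle $X_-$ has $s$ bands, $r-1$ singularities, and the same graph as
$T'$.
\item
The tangles $Y_1$ and $Y_2$ have $s$ bands and at most $r-1$ singularities.
\item
The tangle $Z$ has $s+1$ bands and $r-1$ singularities.
\end{itemize}
The extra band of $Z$ is compensated by the factor $\delta$ in
\eqref{eq-skein}.

For $T=\emptyset$ the next lemma is Eisermann's theorem on ribbon surfaces,
and the induction on singularities is his \cite{Eis}.

\begin{lem}\label{lem-int}
For every tangle $T$ we have $M(T)\subset\TL_n$. In particular, $M(T)$ is a
finitely generated $R$-module.
\end{lem}

\begin{proof}
Let $T'$ have a band presentation over $T$ with $b$ disks, $s$ bands and $r$
singularities. We show that $\br{T'}\in\delta^{b-s}\TL_n$ by induction on $r$.

Suppose that $r=0$. In each component of the graph, count the number of disks
minus the number of bands. The count is $1$ for a tree which does not contain
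the vertex $T$, and is at most $0$ otherwise. So there are at least $b-s$ such
trees. Each of them gives an embedded disk which is bounded by a component of
$T'$ and is disjoint from the rest of $T'$. Each of these disks contributes a
factor $\delta$ to $\br{T'}$.

Suppose that $r>0$. By induction, $\br{X_-}$, $\br{Y_1}$, $\br{Y_2}$ and
$\delta\br{Z}$ lie in $\delta^{b-s}\TL_n$, and by \eqref{eq-skein} so does
$\br{T'}$. The last assertion holds because $R$ is Noetherian.
\end{proof}

\begin{lem}\label{lem-move}
If $T'$ is a stabilization of $T$, then $\br{T'}-\br{T}\in\mm M(T)$.
\end{lem}

\begin{proof}
Both brackets lie in $M(T)$ and $-A^3\equiv1$ modulo $\mm$, so the choice of
diagrams does not matter. If there is no singularity, then the disks and bands
form disjoint embedded disks, each meeting $T$ in one arc of its boundary, and
$T'$ is isotopic to $T$. Otherwise, draw $T'$ as $X_+$. Since $b=s$, the
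elements $\br{X_-}$, $\br{Y_1}$, $\br{Y_2}$ and $\delta\br{Z}$ lie in $M(T)$.
Thus \eqref{eq-skein} gives
$$\br{X_+}-\br{X_-}=u\bigl(\br{X_-}-\br{Y_1}-\br{Y_2}+\delta\br{Z}\bigr)
\in\mm M(T).$$
As $X_-$ is a stabilization of $T$ with fewer singularities, the lemma follows
by induction.
\end{proof}

We can now cancel a stabilization.

\begin{lem}\label{lem-cancel}
If $T'$ is a stabilization of $T$, then $M(T')_\mm=M(T)_\mm$.
\end{lem}

\begin{proof}
We have $M(T')\subset M(T)$ by \eqref{eq-mono}. Let $T\to_cS$, and consider
the band presentations of $S$ and of $T'$ over $T$. By isotopies preserving
$T$, we shrink the disks and make the bands thin, so that each presentation
lies close to a $1$-complex. By general position we may then assume that the
disks and bands of one presentation are disjoint from those of the other. Let
$S'$ be the tangle obtained by using both presentations at once. Then
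$T'\to_cS'$, and $S'$ is a stabilization of $S$. The first fact gives
$\delta^{-c}\br{S'}\in M(T')$. The second, with Lemma~\ref{lem-move} and
\eqref{eq-mono}, gives
$$\delta^{-c}\br{S}-\delta^{-c}\br{S'}\in\mm\,\delta^{-c}M(S)\subset\mm M(T).$$
Since the elements $\delta^{-c}\br{S}$ generate $M(T)$, we obtain
$$M(T)=M(T')+\mm M(T).$$
The module $M(T)$ is finitely generated by Lemma~\ref{lem-int}, so Nakayama's
lemma applies.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{th-inv}$]
Take $c$ and $T'$ as in Lemma~\ref{lem-normal}. By Lemma~\ref{lem-cancel} and
\eqref{eq-mono},
$$M(T_1)_\mm=M(T')_\mm\subset\delta^cM(T_0)_\mm.$$
A concordance has $c=0$ and can be read in both directions.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{th-surface}$]
We may regard $F$ as a cobordism from $\emptyset$ to $L$, with $n=0$.
Theorem~\ref{th-inv} and Lemma~\ref{lem-int} give
$$\br{L}\in\delta^{\chi(F)}M(\emptyset)_\mm\subset\delta^{\chi(F)}R_\mm.$$
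So $\delta^{\chi(F)}$ divides $f\br{L}$ for some $f\in R\setminus\mm$. Since
$f$ is coprime to $\delta$, it divides $\br{L}$.
\end{proof}

For Theorem~\ref{th-main} we fix $n\ge1$ and work over the $2$-adic numbers.
Put
$$P=\Q_2[A]/(A^4+1)^n,\qquad E=\TL_n\otimes_RP.$$
Thus $E$ is a finite-dimensional $\Q_2$-algebra. We use the same notation for
an element of $\TL_n$ and for its image in $E$. Let $B\subset E$ be the
$P$-submodule generated by the image of $M(\mathbf 1_n)$. Stacking band
presentations shows that $B$ is a subalgebra containing $1$. Being a linear
subspace, it is closed in $E$.

If $\mathbf 1_n\to_cS$, then the closure $\widehat S$ satisfies
$\emptyset\to_{n+c}\widehat S$. By Lemma~\ref{lem-int} it follows that
$\tr M(\mathbf 1_n)\subset\delta^nR$. Hence the induced map $\tr:E\to P$
satisfies
\begin{equation}\label{eq-trace}
\tr(B)=0.
\end{equation}

Let $P_0\subset P$ be the $\Z_2$-subalgebra generated by $A^{\pm1}$ and the
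nilpotent element $\nu=(A^4+1)/2$, and put $\Lambda=\TL_n\otimes_RP_0$. This
is a subring of $E$ which is finitely generated as a $\Z_2$-module. Since
$u=2(\nu-1)$, a congruence modulo $u^k$ in $\TL_n$ gives a congruence modulo
$2^k\Lambda$. In particular, for every string link $T$ the element $[T]$ lies
in $1+2\Lambda$, and so it is a unit of $\Lambda$.

\begin{lem}\label{lem-approx}
If $T\in\G_k$, then $[T]$ lies in the subring
$\Lambda_k=(B\cap\Lambda)+2^k\Lambda$.
\end{lem}

\begin{proof}
Let $S$ be a slice string link. By Theorem~\ref{th-inv} we have
$f[S]\in M(\mathbf 1_n)$ for some $f\in R\setminus\mm$. As $f$ is coprime to
$\delta$, it is invertible in $P$, and so $[S]\in B$. The inverse of $[S]$ is
a polynomial in $[S]$ over $\Q_2$. Therefore $[S]^{\pm1}\in B\cap\Lambda$.

If $T$ and $T'$ are concordant, then $T\overline{T'}$ and $T'\overline{T'}$
are slice, and
$$[T]=[T\overline{T'}]\,[T'\overline{T'}]^{-1}\,[T'].$$
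So the condition $[T]\in\Lambda_k$ is preserved by concordance. By
Section~\ref{subsec-Ck} it is also preserved by $C_k$-moves, and it holds for
$\mathbf 1_n$.
\end{proof}

\begin{proof}[Proof of Theorem~$\ref{th-main}$]
(i) Let $T$ be a string link with closure $L$, and put $x=[T]$. The linking
numbers of $T$ vanish, so $x\in1+4\Lambda$. All Milnor invariants of all
powers of $T$ vanish. Applying Theorem~\ref{th-CST} for $k=1,2,3,\dots$ in
turn, we find that
$$T^{2^j}\in\G_{2j+2}\qquad(j\ge0).$$
By Lemma~\ref{lem-approx} there are elements $y_j\in B\cap\Lambda$ such that
$x^{2^j}\equiv y_j$ modulo $2^{2j+2}\Lambda$. In particular
$y_j\in1+4\Lambda$.

The logarithm series converges on $1+4\Lambda$, with values in $4\Lambda$, and
the exponential series inverts it. The logarithm also preserves congruences
modulo $2^k\Lambda$. Indeed, if $v,w\in4\Lambda$ and $v-w\in2^k\Lambda$, then
$$\frac{v^m-w^m}{m}=\frac1m\sum_{i=0}^{m-1}v^i(v-w)w^{m-1-i}
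\in\frac{4^{m-1}}{m}\,2^k\Lambda\subset2^k\Lambda$$
for each $m\ge1$. Consequently $2^j\log x\equiv\log y_j$ modulo
$2^{2j+2}\Lambda$. Dividing by $2^j$, we obtain
$$\log x-2^{-j}\log y_j\in2^{j+2}\Lambda.$$
Since $B$ is a closed $\Q_2$-subalgebra, it contains each $2^{-j}\log y_j$,
hence their limit $\log x$, and hence $x=\exp(\log x)$. Now \eqref{eq-trace}
shows that $[L]=\tr[T]$ is zero in $P$. As $A^4+1$ is monic, $\delta^n$
divides $[L]$ in $R$. Thus $V(O^n)$ divides $V(L)$. Both lie in
$t^{(n-1)/2}\Z[t^{\pm1}]$, so the quotient $W(L)$ lies in $\Z[t^{\pm1}]$.

(ii) Put $Q=W(L)-V(K_1)\cdots V(K_n)$, which lies in $\Z[t^{\pm1}]$ by (i). We
use the facts of Section~\ref{subsec-values}. By (III), every sublink with at
least two components has zero Conway polynomial. We have
$W(L)=\sum_{L'\subset L}\Phi(L')$ and $V(K_i)=1+\Phi(K_i)$, so that
$$Q=\sum_{L'\subset L,\ |L'|\ge2}
\Bigl(\Phi(L')-\prod_{K_i\subset L'}\Phi(K_i)\Bigr).$$
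By (I), each $\Phi(K_i)$ vanishes to order at least $2$ at $t=1$, and each
$\Phi(L')$ in this sum vanishes to order at least $4$. Hence $(t-1)^4$ divides
$Q$. By (II), we have $\Arf(L)\equiv\sum_i\Arf(K_i)$ modulo $2$, and so $Q$
vanishes at $t=\sqrt{-1}$. Hence $t^2+1$ also divides $Q$, and (ii) follows.
\end{proof}

\begin{proof}[Proof of Corollary~$\ref{cor-slice}$]
The Milnor invariants of a topologically slice link vanish by Stallings'
theorem, as in \cite{Cas}. Those of a boundary link vanish because its
longitudes lie in every term of the lower central series of the link group. So
Theorem~\ref{th-main} applies. The value of $(t-1)^4(t^2+1)$ at $t=-1$ is
$32$, which gives \eqref{eq-32}. If $L$ is topologically slice, then each
$\det(K_i)$ is an odd square by the Fox-Milnor condition, and hence is
congruent to $1$ modulo $8$.
\end{proof}

\end{document}
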